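\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}\newcommand{\bB}{\mathbf{B}}\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}\newcommand{\bM}{\mathbf{M}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}\newcommand{\bW}{\mathbf{W}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\Zp}{\mathbb{Z}_p}\newcommand{\DD}{\mathbb{D}}
\newcommand{\tl}{\mathrm{tl}}\newcommand{\hd}{\mathrm{hd}}
\newcommand{\AS}{\textsc{AnotherSol}}

\begin{document}

\title{Enumeration of Solutions of Constraint Satisfaction Problems over Finite Domains: A Quasi-Polynomial Dichotomy}
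\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Boolean constraint languages whose solutions can be listed efficiently have been known since 1997. For arbitrary finite domains, the classification has remained open. We obtain it up to quasi-polynomial factors. We introduce an algebraic condition on a finite constraint language. If the condition holds, the first $k$ solutions of an instance with $n$ variables can be listed in time $(k+2)^{O(\log^2 (n+1))}$ times a polynomial. If it fails, it is NP-complete to decide whether a given list of constantly many solutions misses a solution. Unless NP has quasi-polynomial algorithms, the condition therefore characterizes enumeration in output quasi-polynomial time. Unless $\mathrm{P}=\mathrm{NP}$, it characterizes the languages for which any fixed number of solutions can be found in polynomial time.

\medskip\noindent
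\textbf{\textit{Index terms---}} Constraint satisfaction, Enumeration, Dichotomy, Polymorphisms, Quasi-polynomial time
\end{abstract}

\section{Introduction}
A constraint satisfaction problem (CSP) asks for an assignment of values to variables that satisfies given constraints. If the constraints are built from a fixed finite set $\Gamma$ of relations on a finite domain, the problem is either in P or NP-complete, as proved by Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk}.

Applications such as query evaluation need all solutions. There may be exponentially many, so the running time is measured against the input and the number of solutions produced~\cite{JYP}. The enumeration problem for CSPs asks for which languages $\Gamma$ this can be done efficiently.

To see how enumeration differs from decision, consider homomorphisms from a connected graph with $n$ vertices to a triangle with an additional isolated loop. One solution is obvious, and finding a second one amounts to $3$-coloring. Now replace the loop by two adjacent looped vertices. The hard solutions are still there, but there are $2^n$ obvious ones, and listing them pays for an exhaustive search. The complexity thus depends on how many easy solutions necessarily accompany a hard subproblem.

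Creignou and H\'ebrard~\cite{CH} solved the Boolean case. There, efficient enumeration is possible exactly if the CSP stays tractable when variables may be fixed to constants. This condition is sufficient on every domain~\cite{Cohen}. Schnoor and Schnoor~\cite{SS} showed that it is no longer necessary on three elements. They gave further enumeration algorithms and a partial classification for that domain. Bulatov et al.~\cite{BDGM} studied restrictions on the structure of instances. We are not aware of a published classification that covers all finite domains.

In this paper, we classify all finite languages up to quasi-polynomial factors (Theorem~\ref{main} and Corollary~\ref{cor}). The dividing line is an algebraic condition, which we call being \emph{exposed}. For an exposed language, every subproblem has a tractable relaxation whose solutions can be combined into real solutions (Theorem~\ref{relax}). If the relaxation leaves much freedom, we obtain many real solutions. Otherwise, it narrows down the search. For every other language, we construct NP-hard instances that have only constantly many solutions in the negative case (Theorem~\ref{hard}).

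Our upper bound is quasi-polynomial, and we do not prove that it can be made polynomial. Section~\ref{complexity} describes an obstacle. The lower bound does exclude output polynomial algorithms for all languages that are not exposed, assuming only $\mathrm{P}\ne\mathrm{NP}$.

Several ingredients come from earlier work. Factoring through a finite tractable structure is the notion of finite tractability for promise CSPs~\cite{AB}. Exponential structures are due to Lov\'asz~\cite{Lovasz}. Our branching rule adapts the counting of shattered sets by Alon et al.~\cite{AHHM}. The reduction extends the standard gadgets for minor conditions~\cite{BBKO} by a symmetrization step. Lemma~\ref{alt} is a version of the classification of term minimal strictly simple algebras by Szendrei~\cite{Szendrei}, for which we include a direct proof. A dichotomy between quasi-polynomial time and NP-completeness was earlier obtained by Feder and Hell~\cite{FH} for full CSPs.

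\section{Preliminaries}
A \emph{constraint language} $\Gamma$ is a finite set of relations on a finite domain $D$. An \emph{instance} $I$ consists of a set of $n\ge1$ variables and constraints $R(v_1,\dots,v_r)$ with $R\in\Gamma$. Its size is $\|I\|$. A \emph{solution} is an assignment that satisfies all constraints. Constants in $O(\cdot)$ may depend on $\Gamma$.

In the problem $\AS(\Gamma)$, we are given $I$ and a set $S$ of its solutions. We have to find a solution outside $S$ or report that there is none. The decision version is in NP.

A function is \emph{quasi-polynomial} if it is $2^{(\log t)^{O(1)}}$, and QP is the corresponding time class. An enumeration runs in \emph{incremental} quasi-polynomial time if it lists $k$ solutions (or all, if there are fewer) in time quasi-polynomial in $\|I\|+k$. It runs in \emph{output} quasi-polynomial time if its total time is quasi-polynomial in $\|I\|$ plus the number of solutions. The polynomial notions are analogous.

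\subsection{Sorted Structures}
All structures are finite and sorted. A structure $\bB$ has a set $B_\sigma$ for each sort $\sigma$, and every relation symbol prescribes the sorts of its arguments. Homomorphisms and products are defined sortwise. A \emph{template} is a structure whose sorts and relations are nonempty. It is \emph{trivial} if every sort has one element. A map is \emph{constant} if it is constant on every sort.

A \emph{substructure} consists of some of the elements and some of the tuples; it need not be induced. The \emph{image} of a homomorphism consists of the images of elements and tuples. A \emph{retraction} is an endomorphism $e$ with $ee=e$. Every endomorphism has a power that is a retraction. An injective endomorphism is an automorphism, and its inverse is one of its powers.

Let $F\colon\bB^Y\to\bH$ be a homomorphism. Its \emph{diagonal} is $x\mapsto F(x,\dots,x)$. For $\pi\colon Y\to Y'$, its \emph{minor} $F^\pi\colon\bB^{Y'}\to\bH$ is given by $F^\pi(\lambda)=F(\lambda\circ\pi)$. A \emph{polymorphism} of $\bB$ is a homomorphism $\bB^Y\to\bB$, and it is \emph{idempotent} if its diagonal is the identity. We call a template \emph{cyclic} if it has an idempotent polymorphism $c$ of some arity $r\ge2$ with $c(x_1,\dots,x_r)=c(x_2,\dots,x_r,x_1)$. The known results that we use are stated in Appendix~\ref{aux}.

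\section{Main Idea of the Approach}\label{idea}
We search for solutions by restricting each variable to a \emph{list}, that is, to a nonempty subset of $D$. Let $\cL$ be a nonempty family of lists. We take the members of $\cL$ as sorts. There is a relation symbol for each $R\in\Gamma$ and $L_1,\dots,L_r\in\cL$ such that $R\cap(L_1\times\dots\times L_r)\neq\emptyset$. We define two templates in this signature.
\begin{itemize}
\item In $\bB_\cL$, the sort $L$ is the set $L$, and the symbol denotes $R\cap(L_1\times\dots\times L_r)$.
\item In $\bH_\cL$, every sort is a copy of $D$, and the symbol denotes $R$.
\end{itemize}
An instance with lists from $\cL$, in which each constraint can be satisfied within its lists, is a structure in this signature. Its homomorphisms to $\bB_\cL$ are the solutions that respect the lists. Its homomorphisms to $\bH_\cL$ are all its solutions. Conversely, every structure in this signature is an instance over $\Gamma$.

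\begin{definition}
Fix $\cL$. A template $\bB$ is \emph{exposed} if, for some $m\ge1$, a nonconstant homomorphism $\bB^m\to\bH_\cL$ factors as $\bB^m\to\bT\to\bH_\cL$ with $\bT$ cyclic. It is \emph{hidden} if some power of $\bB$ has a nonconstant homomorphism to $\bH_\cL$, but $\bB$ is not exposed.

The language $\Gamma$ is \emph{exposed} if $\bB_\cL$ is exposed for every family $\cL$ that contains a list with at least two elements. Otherwise, some $\bB_\cL$ is hidden.
\end{definition}

The homomorphism in the definition turns $m$ solutions within the lists into another solution. This seems useless, because solutions within the lists may be hard to find. The next result shows that solutions of a tractable relaxation can be used in their place.

\begin{theorem}\label{relax}
Let $f\colon\bB^m\to\bH$ factor through a cyclic template. Then there are a cyclic template $\bM$ and homomorphisms $\iota\colon\bB\to\bM$ and $\Phi\colon\bM^m\to\bH$ with $\Phi(\iota b_1,\dots,\iota b_m)=f(b_1,\dots,b_m)$.
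\end{theorem}
\begin{proof}
Write $f=\varphi\psi$, where $\psi\colon\bB^m\to\bT$ and $\bT$ is cyclic. For a template $\bP$, let $\bT^\bP$ consist of all maps $P_\sigma\to T_\sigma$. A tuple of maps belongs to a relation if it sends every tuple of that relation in $\bP$ to a tuple of that relation in $\bT$. The cyclic polymorphism of $\bT$ acts pointwise on $\bT^\bP$.

A homomorphism $\psi'\colon\bP\times\bB\to\bT$ is the composition of the homomorphism $b\mapsto\psi'(\cdot,b)$ from $\bB$ to $\bT^\bP$ with the evaluation homomorphism $\bP\times\bT^\bP\to\bT$. We apply this to the $m$ factors of $\bB^m$ one after another, taking for $\bP$ the product of the other current factors. This gives homomorphisms $\iota_i\colon\bB\to\bM_i$ and $\Psi\colon\bM_1\times\dots\times\bM_m\to\bT$ with $\Psi(\iota_1b_1,\dots,\iota_mb_m)=\psi(b_1,\dots,b_m)$.

All $\bM_i$ have cyclic polymorphisms of the same arity, so $\bM=\prod_i\bM_i$ is cyclic. Let $\iota=(\iota_1,\dots,\iota_m)$, and let $\Phi$ apply $\varphi\Psi$ to the $i$th components of the $i$th arguments.
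\end{proof}

\begin{example}\label{ex}
Let $Q=\{2,3,4\}$ and $D=Q\cup\{0,1\}$. Let $\Gamma$ consist of the relations
\[
R_x=(Q^2\setminus\{(x,x)\})\cup\{(0,0),(0,1),(1,0)\},\qquad x\in Q.
\]
The substructure on $\{0,1\}$ is cyclic, as witnessed by the minimum. Consider a family $\cL$ with a non-singleton list.
\begin{itemize}
\item If some list contains $Q$, we map the triple $(2,3,4)$ to $1$ and all other triples to $0$.
\item If some non-singleton list contains $1$, we map $1$ to $1$ and all other values to $0$.
\item Otherwise, $\bB_\cL$ is itself cyclic. We map a triple containing $0$ to $0$, and any other triple to its majority value.
\end{itemize}
Hence $\Gamma$ is exposed, although its restriction to $Q$ expresses $3$-coloring.

Suppose that each pair of $n\ge 2$ variables carries one constraint. Then there are $n+1$ solutions over $\{0,1\}$. Deciding whether there is another solution is the $3$-compatible coloring problem~\cite{FH,CPPW}.\qed
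\end{example}

\section{Hidden Templates and Hardness}
In this section, we fix $\cL$ such that $\bB_\cL$ is hidden, and write $\bH=\bH_\cL$. We first show that being hidden passes to suitable images.

Let $\cF$ be a nonempty family of homomorphisms from powers of a template $\bB$ to a fixed power of $\bH$. It is \emph{linked} if there are elements $b_\sigma\in B_\sigma$, one for each sort, such that $F(b_\sigma,\dots,b_\sigma)$ is the same for all $F\in\cF$. The \emph{image} of $\cF$ is the union $\bW$ of the images of its members. For a homomorphism $g$ defined on $\bW^k$, a \emph{composite} is a map
\[
(\bar x_1,\dots,\bar x_k)\mapsto g(F_1(\bar x_1),\dots,F_k(\bar x_k)),\qquad F_i\in\cF,
\]
with disjoint blocks of arguments. Composites are homomorphisms defined on powers of $\bB$. The image of $g$ is the union of their images.

\begin{lemma}\label{inherit}
If $\bB$ is hidden and the image $\bW$ of a linked family is nontrivial, then $\bW$ is hidden.
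\end{lemma}
\begin{proof}
Some projection $\bW\to\bH$ is nonconstant. If $g\colon\bW^k\to\bH$ factors through a cyclic template, then so does every composite, and hence all composites are constant. They agree on the tuples $(b_\sigma,\dots,b_\sigma)$, so $g$ is constant.
\end{proof}

We reduce from a CSP whose local solutions are all symmetric to each other. Let $p$ and $q$ be primes with $q\mid p-1$, and let $U$ be the subgroup of order $q$ of $\Zp^*$. The digraph $\DD$ has vertex set $\Zp$ and arc set $X=\{(x,y)\mid y-x\in U\}$. Let $\tl,\hd\colon X\to\Zp$ give the tail and the head of an arc. The group $G$ of maps $x\mapsto ux+b$, where $u\in U$ and $b\in\Zp$, acts on $\DD$. It has order $pq$ and acts regularly on $X$.

Let $T\colon\bC^G\to\bC$ be an idempotent polymorphism of a template $\bC$. For $Y\in\{X,\Zp\}$, we define an endomorphism of $\bC^Y$ by
\[
T_Y(\kappa)(y)=T\bigl((\kappa(\gamma y))_{\gamma\in G}\bigr).
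\]
Choose $r\geq1$ such that $\rho=T_X^r$ is a retraction, and put $\rho'=T_{\Zp}^r$. Both maps fix all constant tuples. Since $\tl$ and $\hd$ commute with $G$,
\begin{equation}\label{commute}
\rho(\lambda\circ\pi)=\rho'(\lambda)\circ\pi\qquad\text{for }\pi\in\{\tl,\hd\}.
\end{equation}
The following proposition is the algebraic core of the reduction. It is proved in Appendix~\ref{core}.

\begin{proposition}\label{gadget}
There are a non-cyclic template $\bC$ with a nonconstant homomorphism $\delta_0\colon\bC\to\bH$, primes $p,q$, and an idempotent polymorphism $T$ as above with the following property.

Let $\cF$ be a family of homomorphisms $F\colon\bC^X\to\bH$ that satisfy $F\rho=F$ and have a common diagonal $\delta$. If the image $\bW$ of $\cF$ is nontrivial, then there are endomorphisms $\alpha_1,\dots,\alpha_k$ of $\bC$ and a homomorphism $g\colon\bW^k\to\bC$ such that $g(\delta\alpha_1x,\dots,\delta\alpha_kx)=x$ for all $x$.
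\end{proposition}

\begin{theorem}\label{hard}
If $\Gamma$ is not exposed, there is a constant $k_0$ such that the decision version of $\AS(\Gamma)$ is NP-complete on inputs with $|S|\le k_0$.
\end{theorem}
\begin{proof}
We use the objects of Proposition~\ref{gadget}. The digraph $\DD$ is strongly connected and has no loop. It has a closed walk of length $p$, obtained by repeatedly adding $1$. It also has one of length $q$, since the elements of $U$ sum to zero. Thus it has no homomorphism to a directed cycle of length greater than one. By Lemma~\ref{smooth}, it is NP-complete to decide whether a digraph $J$ maps to $\DD$. As $\DD$ is vertex-transitive, we may glue the components of $J$ at a single vertex. We therefore assume that $J$ is connected and has an arc.

The instance $I$ has a copy of $\bC^{\Zp}$ for each vertex of $J$ and a copy of $\bC^X$ for each arc. For each arc $j=(u,v)$, we make the following identifications:
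\begin{itemize}
\item $\lambda$ in the copy of $u$ with $\lambda\circ\tl$ in the copy of $j$;
\item $\lambda$ in the copy of $v$ with $\lambda\circ\hd$ in the copy of $j$;
\item $\kappa$ with $\rho(\kappa)$ in the copy of $j$.
\end{itemize}
A solution of $I$ is thus a family of homomorphisms $F_u$ and $F_j$ to $\bH$ satisfying
\begin{equation}\label{tables}
F_u=F_j^{\tl},\qquad F_v=F_j^{\hd},\qquad F_j\rho=F_j.
\end{equation}
Let $S$ be the set of solutions that are constant on every sort. Then $|S|\le|D|^{|\cL|}$, and $I$ and $S$ are computable in polynomial time.

Suppose that $\varphi\colon J\to\DD$ is a homomorphism. Put $F_j(\kappa)=\delta_0(\rho(\kappa)(\varphi(j)))$ and $F_u(\lambda)=\delta_0(\rho'(\lambda)(\varphi(u)))$. Equation~\eqref{commute} and $\rho\rho=\rho$ give~\eqref{tables}. The diagonals equal $\delta_0$, so this solution is not in $S$.

Conversely, consider a solution outside $S$. Since $J$ is connected, all $F_u$ and $F_j$ have the same diagonal. Every variable lies in the copy of an arc, so the family of the $F_j$ has a nontrivial image. This image contains the images of the $F_u$. Take $g$ and $\alpha_1,\dots,\alpha_k$ from Proposition~\ref{gadget}. For each vertex or arc $w$, define
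\[
\tilde F_w(\kappa)=g\bigl(F_w(\alpha_1\circ\kappa),\dots,F_w(\alpha_k\circ\kappa)\bigr).
\]
These are idempotent polymorphisms of $\bC$ with $\tilde F_u=\tilde F_j^{\tl}$ and $\tilde F_v=\tilde F_j^{\hd}$ for $j=(u,v)$. Let $d$ be the map of Lemma~\ref{dictator}. Then $d(\tilde F_j)$ is an arc of $\DD$ from $d(\tilde F_u)$ to $d(\tilde F_v)$. Hence $J$ maps to $\DD$.
\end{proof}

\section{Computation of Solutions}
We now turn to exposed languages. The algorithm repeats one step, which either finds a new solution or shortens lists. We fix the notation for this step.

\begin{assumption}\label{ass}
The language $\Gamma$ is exposed, and $(I,S)$ is an input of $\AS(\Gamma)$. The variables have lists, not all of them singletons, and each constraint can be satisfied within its lists. Let $\cL$ be the family of lists in use.

Let $f\colon\bB_\cL^m\to\bH_\cL$ witness that $\bB_\cL$ is exposed, and take $\bM,\iota,\Phi$ from Theorem~\ref{relax}. Fix $L\in\cL$ and $\bar a,\bar b\in L^m$ with $f(\bar a)\ne f(\bar b)$. Let $V_L$ be the set of variables with list $L$.\qed
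\end{assumption}

There are finitely many families $\cL$, so $f$, $\bM$, $\iota$ and $\Phi$ can be built into the algorithm.

A partial map $h$ from $V_L$ to $L$ is \emph{feasible} if $\iota h$ extends to a homomorphism $I\to\bM$. By Lemma~\ref{tractable}, we can test this and find an extension in polynomial time. The restriction of a solution within the lists is feasible. Applying $\Phi$ to $m$ extensions gives the following fact.
\begin{itemize}
\item[$(*)$] Given feasible $h_1,\dots,h_m$ with a common domain, we can find in polynomial time a solution of $I$ that has the value $f(h_1(v),\dots,h_m(v))$ at each $v$ in this domain.
\end{itemize}

A \emph{refinement} is a collection of list assignments with two properties. Each of them replaces the list of every variable in $V_L$ by a nonempty proper subset of $L$ and keeps all other lists. Every solution within the old lists lies within one of the new assignments.

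\subsection{Construction of the Refinements}
\begin{lemma}\label{refine}
Under Assumption~\ref{ass}, a solution outside $S$ or a refinement can be computed in time $(|S|+2)^{O(\log^2(n+1))}\|I\|^{O(1)}$.
\end{lemma}
\begin{proof}
Say that $h$ \emph{shatters} a set $W\subseteq V_L$ disjoint from its domain if $h\cup h'$ is feasible for every $h'\in L^W$. Let $\ell$ be the least nonnegative integer with $2^\ell>|S|$.

We first test whether the empty map shatters some $W$ of size $\ell$. If so, $(*)$ gives a solution for each of the $2^\ell$ ways to assign $f(\bar a)$ or $f(\bar b)$ to the variables of $W$. One of these solutions is outside $S$.

Otherwise, every set shattered by any $h$ has fewer than $\ell$ elements. For $V'\subseteq V_L$ disjoint from the domain of $h$, let $w(h,V')$ be the number of subsets of $V'$ shattered by $h$. It is at most $(n+1)^\ell$, and it is positive exactly if $h$ is feasible. It can be computed with at most $((n+1)|L|)^\ell$ feasibility tests.

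Let $v\in V'$ and $V''=V'\setminus\{v\}$. We claim that
\begin{equation}\label{count}
\sum_{a\in L}w(h\cup\{v\mapsto a\},V'')\le(|L|-1)\,w(h,V').
\end{equation}
Indeed, every set $W$ counted on the left is shattered by $h$. It is counted $|L|$ times only if $h$ also shatters $W\cup\{v\}$. Since $|L|\ge2$, the claim follows.

We build a search tree with root $(\emptyset,V_L)$. A node $(h,V')$ with $h$ infeasible is discarded. Otherwise, if $V'=\emptyset$, we output the current lists. If $V'\neq\emptyset$, we choose $v\in V'$ and a value $a$ minimizing the summand in~\eqref{count}. There are two branches:
\begin{enumerate}
\item give $v$ the list $L\setminus\{a\}$ and continue with $(h,V'')$;
\item give $v$ the list $\{a\}$ and continue with $(h\cup\{v\mapsto a\},V'')$.
\end{enumerate}
A solution within the old lists determines a path on which no node is discarded. The output is therefore a refinement.

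The first branch does not increase $w$. The second multiplies it by at most $1-1/|L|$. Hence a path to a retained node takes the second branch at most $|L|\,\ell\ln(n+1)$ times. The tree has depth at most $n$, so it has $2^{O((\ell+1)\log^2(n+1))}$ nodes.
\end{proof}

If only a few solutions are known, a simpler rule is faster.

\begin{lemma}\label{few}
Under Assumption~\ref{ass}, a solution outside $S$ or a refinement can be computed in time $2^{2^{O(|S|+1)}}\|I\|^{O(1)}$.
\end{lemma}
\begin{proof}
Call two variables of $V_L$ equivalent if they have equal values in every member of $S$. There are at most $|D|^{|S|}$ classes. Choose a representative of each class. For every assignment $h$ of values in $L$ to the representatives, we construct one list assignment.

A representative $u$ receives the list $\{h(u)\}$. Let $v$ be another variable in the class of $u$. If $h\cup\{v\mapsto a\}$ is infeasible for some $a\in L$, then $v$ receives $L\setminus\{a\}$. Otherwise, $(*)$ gives two solutions with the same value $f(h(u),\dots,h(u))$ at $u$, and with the values $f(\bar a)$ and $f(\bar b)$ at $v$. One of them has different values at $u$ and $v$, and so it is outside $S$.

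If no new solution is found, the constructed assignments form a refinement.
\end{proof}

\subsection{Main Result}
\begin{theorem}\label{main}
Let $\Gamma$ be a finite constraint language over a finite domain.
\begin{enumerate}
\item If $\Gamma$ is exposed, then $\AS(\Gamma)$ is solvable in time $(|S|+2)^{O(\log^2(n+1))}\|I\|^{O(1)}$, and also in time $2^{2^{O(|S|+1)}}\|I\|^{O(1)}$.
\item Otherwise, its decision version is NP-complete, even for $|S|$ bounded by a constant.
\end{enumerate}
\end{theorem}
\begin{proof}
The second part is Theorem~\ref{hard}. For the first, we give every variable the list $D$ and proceed recursively. If some constraint cannot be satisfied within its lists, we discard the list assignment. Otherwise, if all lists are singletons, they form a solution, and we check whether it is in $S$. In the remaining case, we apply Lemma~\ref{refine} or Lemma~\ref{few}, and either stop with a new solution or recurse on each member of the refinement. If no new solution has been found at the end, there is none.

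Each step removes a list $L$ from $\cL$ and adds fewer than $2^{|D|}$ smaller lists. It thus decreases $\sum_{L\in\cL}2^{|D||L|}$. The depth of the recursion is therefore bounded in terms of $|D|$, and both time bounds follow.
\end{proof}

\begin{corollary}\label{cor}
If $\mathrm{NP}\not\subseteq\mathrm{QP}$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is exposed;
\item solutions can be enumerated in incremental quasi-polynomial time;
\item solutions can be enumerated in output quasi-polynomial time.
\end{enumerate}
If $\mathrm{P}\ne\mathrm{NP}$, then every language with an output polynomial enumeration is exposed. Under the same assumption, $\Gamma$ is exposed if and only if, for every fixed $k$, one can list $k$ solutions (or all, if there are fewer) in polynomial time.
\end{corollary}
\begin{proof}
The algorithms are obtained by calling $\AS(\Gamma)$ repeatedly, starting from $S=\emptyset$. For the lower bounds, let $\Gamma$ not be exposed, and take an input $(I,S)$ with $|S|\le k_0$. We run an enumeration algorithm for the time it is allowed on an instance with at most $k_0$ solutions. There is no solution outside $S$ exactly if the algorithm halts with output $S$. Listing $k_0+1$ solutions also decides this question. The claims now follow from Theorem~\ref{hard}.
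\end{proof}

\subsection{Complexity}\label{complexity}
Our algorithm covers all solutions by smaller list assignments. For the problem in Example~\ref{ex}, this includes covering all $3$-compatible colorings by assignments of lists of size at most two. Bousquet et al.~\cite{BLT} showed that polynomial coverings of this kind exist if and only if polynomial clique--stable set separators exist. G\"o\"os~\cite{Goos} proved that they do not. Thus the refinements cannot have polynomial size in general.

This is not a lower bound for enumeration itself. Indeed, $3$-compatible coloring is in P by an algorithm of Cygan et al.~\cite{CPPW}. An incremental polynomial algorithm for all exposed languages would have to contain that result as a special case.

\section{Conclusion}
We have classified the enumeration of solutions for all finite constraint languages up to quasi-polynomial factors. One algebraic condition separates the languages with an incremental quasi-polynomial algorithm from those for which a constant number of solutions is already NP-hard to extend. It remains open whether every exposed language admits incremental polynomial enumeration. We have also not addressed polynomial delay, or how to test whether a given language is exposed.

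\appendix
\section{Proof of Proposition~\ref{gadget}}\label{core}
There are finitely many hidden substructures of $\bH$, and $\bB_\cL$ is one of them. Choose one, $\bB_0$, that is maximal in the homomorphism preorder. Let $\bC_0$ be a smallest image of a retraction of $\bB_0$. Every endomorphism of $\bC_0$ is an automorphism.

Suppose first that $\bC_0$ is nontrivial. By Lemma~\ref{inherit}, it is hidden, and so it is not cyclic. We take $\bC=\bC_0$, the inclusion as $\delta_0$, any admissible $p,q$, and a projection as $T$. The family $\cF$ in the proposition is linked, so its image $\bW$ is a hidden substructure of $\bH$. Since $\bB_0\to\bC\to\bW$, maximality gives a homomorphism $g\colon\bW\to\bC$. Then $g\delta$ is an automorphism. Composing $g$ with its inverse proves the proposition with $k=1$.

In the rest of the proof, $\bC_0$ is trivial. A \emph{zero} of a template is a choice of an element $0$ in each sort such that every relation contains $(0,\dots,0)$. A template with a chosen zero is \emph{pointed}, and its powers are pointed coordinatewise. The template $\bC_0$ is a zero of $\bB_0$, so a hidden pointed template exists.

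\subsection{Choice of the Template}
Let $Z$ be the set of zeros of $\bH$. We point $\bH^Z$ by $(z)_{z\in Z}$. For a pointed template $\bB$, let $\bB^*$ be the image of the family of all zero-preserving homomorphisms $\bB^m\to\bH^Z$, $m\geq1$. This family is linked.

If $\bB$ is hidden, then so is $\bB^*$. Indeed, take a nonconstant $f\colon\bB^m\to\bH$. Use it in the coordinate $f(0,\dots,0)\in Z$, and use the constant map $z$ in each other coordinate $z$. This shows that $\bB^*$ is nontrivial, and Lemma~\ref{inherit} applies.

Now let $\bW$ be the image of a family of homomorphisms on powers of $\bB$ that all have the same value at zero. We point $\bW$ by this value. Composites of a zero-preserving homomorphism on $\bW^k$ preserve zero, so $\bW^*\subseteq\bB^*$.

Choose a hidden pointed $\bB$ for which $\bB^*$ has the fewest elements, and put $\bA=\bB^*$.

\begin{lemma}\label{onto}
Let $\bW$ be the nontrivial image of a family of homomorphisms from powers of $\bA$ to $\bH$ with a common value at zero. Then every element of $\bA$ is a value of a zero-preserving homomorphism $\bW^k\to\bA$, for some $k$.
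\end{lemma}
\begin{proof}
We have $\bW^*\subseteq\bA^*\subseteq\bB^*=\bA$. By Lemma~\ref{inherit}, $\bW$ is hidden. By minimality, $\bW^*$ contains all elements of $\bA$.
\end{proof}

Fix a sort $\sigma$ with $K=|A_\sigma|\ge2$, and let $c\in A_\sigma^K$ list all elements of $A_\sigma$. Among the zero-preserving retractions of $\bA^K$ that fix $c$, let $\eps_0$ have the smallest image.

We call the zero-preserving polymorphisms of $\bA$ \emph{terms}. They include the zero map, and they turn $A_\sigma$ into an algebra. A \emph{section} is a quotient of a subalgebra of $A_\sigma$. Terms act on every section, and identities between terms hold there. In particular, $\eps_0$ is a $K$-tuple of terms and acts on $N^K$ for every section $N$. Let $N$ be a smallest section on which $\eps_0$ is not identically zero. It exists because $\eps_0(c)=c\ne0$.

The entries of a nonzero fixed point of $\eps_0$ in $N^K$ generate $N$, for otherwise they would generate a smaller such section. Moreover, $N$ is simple. To see this, let $\theta$ be a congruence other than equality. Then $\eps_0$ vanishes on $N/\theta$, so the entries of a nonzero fixed point lie in the class of $0$. This class is a subalgebra, and hence it is all of $N$.

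Consider the zero-preserving retractions $\eps$ of $\bA^K$ that satisfy $\eps=\eps_0\eps\eps_0$ and are not identically zero on $N^K$. Choose one with the smallest image. Let $\bC$ be this image, and let $E=\eps(N^K)$. The entries of every nonzero element of $E$ generate $N$.

Since $\eps\ne0$ and $\bA\subseteq\bH^Z$, some projection $\delta_0\colon\bC\to\bH$ is nonconstant. The template $\bC$ is not cyclic, because otherwise $\delta_0\eps$ would expose $\bA$.

\subsection{Operations on $E$}
An \emph{operation} is a zero-preserving polymorphism $f$ of $\bC$. The map $f(\eps x_1,\dots,\eps x_r)$ is a $K$-tuple of terms, and so $f$ acts on $E$. This action respects projections, composition and identities. Conversely, if $u$ is a $K$-tuple of $rK$-ary terms, then $\eps u$ restricts to an $r$-ary operation. In this subsection, values of operations are taken on $E$ unless stated otherwise.

\begin{lemma}\label{facts}
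The following statements hold.
\begin{enumerate}
\item For $e,e'\in E$ with $e\ne0$, some unary operation maps $e$ to $e'$.
\item A unary operation that is not identically zero on $E$ is an automorphism of $\bC$.
\item Let $\bar x,\bar y\in E^r$ be nonzero. Either some operation vanishes at exactly one of them, or any two operations agree at $\bar x$ if and only if they agree at $\bar y$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement holds because the entries of $e$ generate $N$.

For the second, let $\beta(e)\ne0$, and choose a unary $\gamma$ with $\gamma\beta(e)=e$. Some power of $\gamma\beta$ is a retraction of $\bC$, and it fixes $e$. By the minimality of $\eps$, it is the identity of $\bC$. Hence $\beta$ is injective on $\bC$.

For the third, let $R=\{(u(\bar x),u(\bar y))\mid u\text{ is a term}\}\subseteq N^2$. This is a subalgebra that projects onto $N$ on both sides. View it as a bipartite graph. On each side, being in the same connected component is a congruence of $N$. If both congruences are equality, then $R$ is the graph of a bijection, and the second alternative holds.

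Otherwise, simplicity shows that $R$ is connected. The relation of having a common neighbor is reflexive, so paths can be padded to equal lengths, and $R^K$ is connected as well. Take a path in $R^K$ from $0$ to a nonzero element of $E$, and apply $\eps$ to it. We obtain a path with the same ends and all vertices in $E$. It contains an edge $(e,0)$ or $(0,e)$ with $e\ne0$. This edge is $(u(\bar x),u(\bar y))$ for a $K$-tuple $u$ of terms, and $\eps u$ is the required operation.
\end{proof}

\begin{lemma}\label{alt}
At least one of the following holds.
\begin{enumerate}
\item[(I)] Every operation whose diagonal is zero on $E$ is zero on $E$.
\item[(II)] For every $r\ge2$ coprime to $|E|$, some idempotent $r$-ary polymorphism of $\bC$ is invariant on $E$ under all permutations of its arguments.
\end{enumerate}
\end{lemma}
\begin{proof}
For (II), it suffices to find an operation that is symmetric on $E$ and has a nonzero diagonal. By Lemma~\ref{facts}(2), we can then compose it with the inverse of its diagonal.

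Call an operation $\mu(x,\bar y)$ \emph{absorbing} if it is not identically zero, but vanishes whenever $x=0$ and whenever $\bar y=(0,\dots,0)$.

\emph{Case 1: an absorbing operation exists.} Fix a nonzero $e\in E$. By Lemma~\ref{facts}(1), composing with unary operations gives a binary absorbing $\mu$ with $\mu(e,e)=e$. The \emph{support} of an operation is the set of tuples over $E$ at which it is nonzero. The support of $\mu(x_1,\mu(x_2,\dots,\mu(x_{r-1},x_r)\dots))$ is nonempty and contains only tuples without zero entries. Among the $r$-ary operations whose supports are nonempty subsets of this set, choose $f$ with a minimal support.

Let $\bar x,\bar y$ be in the support of $f$. Suppose that $f'(\bar x)\ne0=f'(\bar y)$ for some operation $f'$. Choose unary $\gamma,\gamma'$ with $\gamma f(\bar x)=e=\gamma'f'(\bar x)$. Then $\mu(\gamma f,\gamma'f')$ has a smaller nonempty support, a contradiction. So any two tuples in the support satisfy the second alternative of Lemma~\ref{facts}(3).

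Fix $\bar x$ in the support, and choose automorphisms $\beta_i$ with $\beta_i(e)=x_i$. The operations $\bar y\mapsto\beta_i^{-1}(y_i)$ all agree at $\bar x$, and hence on the whole support. Thus $f(\beta_1y_1,\dots,\beta_ry_r)$ vanishes unless $y_1=\dots=y_r$, and it is nonzero at $(e,\dots,e)$. This proves (II).

\emph{Case 2: no absorbing operation exists.} Assume that (I) fails. Let $f$ be a nonzero operation with zero diagonal, of the least possible arity $k$. Then $k\ge2$. As $f$ is not absorbing, one of $f(0,\dots,0,x)$ and $f(x_1,\dots,x_{k-1},0)$ is nonzero. In the first case, put $s(x,y)=f(y,\dots,y,x)$. In the second, $f(x,\dots,x,0)$ is nonzero by the minimality of $k$, and we put $s(x,y)=f(x,\dots,x,y)$. After composing with the inverse of $s(\cdot,0)$, we have
\[
s(x,0)=x,\qquad s(x,x)=0.
\]

We claim that operations $f_1(x,\bar y)$ and $f_2(x,\bar y)$ are equal on $E$ if they agree for $x=0$ and for $\bar y=0$. Suppose that they differ at a tuple $\bar z$, which must be nonzero. The tuples $(f_1(\bar z),\bar z)$ and $(f_2(\bar z),\bar z)$ violate the second alternative of Lemma~\ref{facts}(3): compare the first projection with $f_1$ applied to the other arguments. Hence some operation $t$ vanishes at exactly one of them, say at the second. Then
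\[
\bar w\mapsto s\bigl(t(f_1(\bar w),\bar w),\,t(f_2(\bar w),\bar w)\bigr)
\]
is absorbing, a contradiction. By induction on the arity, an operation is therefore determined on $E$ by its values on tuples with at most one nonzero entry.

It follows that $\nu=s(0,\cdot)$ is nonzero, since otherwise $s$ would be the first projection. Put $x+y=s(x,\nu^{-1}y)$. Then $x+0=x=0+x$, and the claim shows that $+$ is commutative and associative on $E$. Also, $x+\nu(x)=0$. Hence $(E,+)$ is an abelian group. The sum $y_1+\dots+y_r$ is symmetric, and its diagonal is nonzero for $r$ coprime to $|E|$. This proves (II).
\end{proof}

\subsection{Completion of the Proof}
By Dirichlet's theorem, there are primes $q>|E|$ and $p\equiv1\pmod q$. If (I) holds, let $T$ be a projection. Otherwise, let $T$ be the polymorphism of arity $|G|=pq$ given by (II).

Let $\cF$, $\delta$ and $\bW$ be as in the proposition. Precomposing the members of $\cF$ with $\eps$ in each argument does not change their images, so Lemma~\ref{onto} applies to $\bW$. We apply it to the $K$ entries of $c$ and concatenate the argument lists. This gives a zero-preserving homomorphism $g_0\colon\bW^k\to\bA^K$, maps $F_i\in\cF$, and tuples $\kappa_i\in C_\sigma^X$ with
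\[
g_0(F_1(\kappa_1),\dots,F_k(\kappa_k))=c.
\]
Every element of $C_\sigma$ arises from $c$ by selecting coordinates and applying $\eps$. Hence there are zero-preserving homomorphisms $v_i\colon\bA^K\to\bC^X$ with $v_i(c)=\kappa_i$. The endomorphism $\eta=g_0(F_1v_1,\dots,F_kv_k)$ of $\bA^K$ preserves zero and fixes $c$.

By the minimality of $\eps_0$, we have $(\eps_0\eta\eps_0)^j=\eps_0$ for some $j\ge1$. Put $g_1=\eps(\eps_0\eta\eps_0)^{j-1}\eps_0g_0\colon\bW^k\to\bC$, and define the operation
\[
\Theta(\lambda_1,\dots,\lambda_k)=g_1(F_1(\lambda_1),\dots,F_k(\lambda_k)),\qquad\lambda_i\in\bC^X.
\]
Since $\eps_0$ and $\eps$ are the identity on $\bC$,
\begin{equation}\label{regen}
\Theta(v_1x,\dots,v_kx)=x
\end{equation}
holds on $\bC$. The restrictions of the $v_i$ to $\bC$ are tuples of unary operations, so~\eqref{regen} also holds on $E$.

We now find unary operations $\alpha_i$ for which the operation $\beta(x)=g_1(\delta\alpha_1x,\dots,\delta\alpha_kx)$ is nonzero on $E$.

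If (I) holds, we take every $\alpha_i$ to be the identity. Then $\beta$ is the diagonal of $\Theta$. As $\Theta$ is nonzero on $E$ by~\eqref{regen}, so is $\beta$.

Otherwise, $T$ is symmetric on $E$ and $G$ acts regularly on $X$. For $\lambda\in E^X$, the tuple $T_X(\lambda)$ is therefore constant, and its value is $T$ applied to the entries of $\lambda$ in any order. Since $T_X$ fixes constant tuples, $\rho(\lambda)$ is the same tuple. Let $\alpha_i(x)$ be $T$ applied to the entries of $v_i(x)$ in a fixed order. The equations $F_i\rho=F_i$ give the identity $\Theta(\lambda_1,\dots,\lambda_k)=\Theta(\rho\lambda_1,\dots,\rho\lambda_k)$, which also holds on $E$. The operation $\beta$ is $\Theta$ applied to the constant tuples with values $\alpha_1x,\dots,\alpha_kx$. Hence~\eqref{regen} shows that $\beta$ is the identity on $E$.

In both cases, $\beta$ is an automorphism of $\bC$ by Lemma~\ref{facts}(2). The homomorphism $g=\beta^{-1}g_1$ has the required property.\qed

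\section{Auxiliary Results}\label{aux}
The first two results are usually stated for a single sort. The sorted versions follow by letting the polymorphisms act coordinatewise on the product of the sorts.

\begin{lemma}[\cite{Bulatov,Zhuk}]\label{tractable}
Let $\bM$ be a cyclic template. Given a structure and a partial map from it to $\bM$, one can decide in polynomial time whether the map extends to a homomorphism, and find an extension if there is one.
\end{lemma}

\begin{lemma}[\cite{Taylor,BK}]\label{dictator}
If a template $\bC$ is not cyclic, there is a map $d$ that assigns to every idempotent polymorphism $F\colon\bC^Y\to\bC$ an element $d(F)\in Y$ such that $d(F^\pi)=\pi(d(F))$ for all $\pi\colon Y\to Y'$.
\end{lemma}

\begin{lemma}[\cite{BKN}]\label{smooth}
Let $\DD$ be a digraph without sources and sinks that does not retract onto a disjoint union of directed cycles. Then deciding whether a given digraph has a homomorphism to $\DD$ is NP-complete.
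\end{lemma}

\end{document}
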